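\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sC}{\mathcal C}
\newcommand{\sP}{\mathcal P}
\newcommand{\sM}{\mathcal M}
\newcommand{\sF}{\mathcal F}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ep}{\varepsilon}

\title[Crystalline Higgs bundles on $p$-adic curves]{Density and scarcity of crystalline Higgs bundles on $p$-adic curves}
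\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $g\geq 2$. We prove that the curves of genus $g$ over $W(\bar\F_p)$ whose uniformizing Higgs bundle is periodic, and hence comes from a crystalline representation, are Zariski dense in moduli modulo every power of $p$. Over an uncountable residue field, we deduce that crystalline Higgs bundles are Zariski dense in every component of the moduli of curves with a stable graded Higgs bundle of rank two, degree zero and nonzero Higgs field, taken up to twist. In contrast, a very general lifting of a curve over a finite field has no stable crystalline Higgs bundle of rank $<2\sqrt{g+1}$ with nonzero Higgs field. The main construction uses Mumford curves in characteristic $p$ to produce unobstructed Higgs-de Rham flows of every large period.
\end{abstract}

\maketitle
\tableofcontents

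\section{Introduction}

Fix an odd prime $p$ and an algebraically closed field $k$ of characteristic $p$. Put $W=W(k)$ and $K=W[1/p]$. Unless stated otherwise, curves are smooth and projective, with geometrically connected fibers of genus $g\geq 2$. We write $m=3g-3$ and $q=p^f$, and $X_n$ for the reduction of a scheme $X$ modulo $p^n$. This paper studies how many graded Higgs bundles on $p$-adic curves come from crystalline representations of the arithmetic fundamental group.

Over $\C$, Hitchin and Simpson showed that every stable graded Higgs bundle of degree zero on a curve comes from a variation of Hodge structure. Lan, Sheng and Zuo \cite{LSZ}, building on Ogus-Vologodsky \cite{OV} and Faltings \cite{Fa}, proposed a $p$-adic counterpart. Consider a Fontaine module over $X/W$ with an action of $W(\F_q)$, and the summand on which this ring acts through $W(\F_q)\subset W$. We call the graded Higgs bundle of this summand \emph{crystalline}. For $k=\bar\F_p$ and weights at most $p-2$, it is shown in \cite{LSZ} that these are exactly the initial terms of periodic Higgs-de Rham flows over $X$. It is also shown there that nilpotent semistable Higgs bundles of degree zero and small rank are preperiodic modulo $p$. The passage from $k$ to $W$ was left open, because Hodge filtrations need not lift.

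The basic example is the \emph{uniformizing Higgs bundle}
$$
E=L\oplus L^{-1},\qquad \theta:L\xrightarrow{\ \sim\ }L^{-1}\otimes\Omega_X .
$$
Call $X/W$ \emph{uniformized} if this Higgs bundle is crystalline for some theta characteristic $L$. Mochizuki's canonical curves \cite{Mo1}, recovered by flows in \cite{LSYZ}, are uniformized. A curve over $k$ has only finitely many such canonical liftings. Modulo $p^n$ they therefore fill $m$ of the $nm$ dimensions of the space of curves over $W_n$. Our first result says that, once the period is allowed to grow, no equation survives.

For a smooth $\Z_p$-scheme $M$, let $J_n(M)$ be its Greenberg transform. This is the smooth $\F_p$-scheme with $J_n(M)(k)=M(W_n)$.

\begin{theorem}[Theorem \ref{density}]\label{A}
Let $M$ be a $\Z_p$-scheme of finite type which is \'etale over $\sM_g$. For every $n\geq1$, the points of $M(W(\bar\F_p))$ which give uniformized curves have Zariski dense image in $J_n(M)$. It suffices to use curves defined over finite unramified extensions of $\Z_p$.
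\end{theorem}

Each of these curves carries a crystalline representation $\pi_1(X_K)\to\GL_2(W(\F_q))$ which plays the role of its Fuchsian group. In the language of Buium \cite{Bu}, the uniformized curves satisfy no nontrivial arithmetic differential equation.

Next we treat all Hodge types in rank two. Let $E^1\oplus E^0$ be a stable graded Higgs bundle of rank two and degree zero with $\theta\neq0$. Then $d=\deg E^1$ lies in $[1,g-1]$, and the zero divisor $D$ of $\theta$ determines the Higgs bundle up to twist by a line bundle of degree zero. Let $\sP_{g,d}$ be the moduli stack of pairs $(X,D)$ with $D$ effective of degree $2g-2-2d$.

\begin{theorem}[Theorem \ref{alltypes}]\label{B}
Suppose $k$ is uncountable, and let $1\leq d\leq g-1$. The points of $\sP_{g,d}(W)$ which are given by crystalline Higgs bundles have Zariski dense image in $\sP_{g,d}\otimes k$. In particular, they are Zariski dense in $\sP_{g,d}\otimes K$.
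\end{theorem}

Thus the rank two correspondence exists on a dense subset of each of these components, for all odd $p$ and all $g$. The last result shows that density cannot be improved to existence on a general curve.

\begin{theorem}[Theorem \ref{general}]\label{C}
On a very general lifting of a curve over a finite field, no stable graded Higgs bundle of rank $<2\sqrt{g+1}$ with nonzero Higgs field comes from a crystalline $\bar\Q_p$-representation.
\end{theorem}

Theorem \ref{C} is a short deduction from theorems of Landesman-Litt \cite{LL} and Abe \cite{Abe}. The new work is in Theorems \ref{A} and \ref{B}. We do not obtain an intrinsic test for crystallinity on a given curve, and we prove no existence result beyond rank two.

We now indicate the relation to earlier work. The idea of canonical liftings of higher period is Mochizuki's. His generalized ordinary theory \cite{Mo2} constructs uniformizations of Lubin-Tate type under an ordinariness hypothesis, and \S3 is a version of that construction. The new points are that the hypothesis holds in every genus for every large period, and that the Witt coordinates of the liftings are maximally inseparable functions of the moduli. The bundles on Mumford curves in \S4 are due to Gieseker \cite{Gi}. They are dormant opers of higher level, whose moduli were shown to be generically \'etale by Wakabayashi \cite{Wa}; we give a direct argument for what we need. The lifting of a curve together with a $p$-divisible group in \S6 follows Xia \cite{Xia}.

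Recently Xu and Zhu \cite{XZ} attached a representation to every rank two semistable Higgs bundle of degree zero with nonzero nilpotent Higgs field, after choosing a suitable lifting of the curve to $B_{\rm dR}^+/\xi^2$. Theirs is a $\C_p$-representation of the \emph{geometric} fundamental group. Ours are crystalline representations of the arithmetic fundamental group, with coefficients finite over $\Q_p$. A rank bound related to Theorem \ref{C}, for a different problem, is due to Pan and Yu \cite{PY}.

Here is the plan. Section 2 computes how the inverse Cartier transform of an oper varies with the curve. Section 3 constructs canonical liftings from an ordinary Frobenius lifting, and Section 4 shows that ordinary Frobenius liftings exist. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections 5, 6 and 7.

\section{Preliminaries on opers and the inverse Cartier transform}

Let $Y$ be a curve over a ring in which $2$ is invertible. An \emph{oper} on $Y$ is a rank two flat bundle $(V,\nabla)$ with trivial flat determinant, together with a line subbundle $L$ such that $\theta:L\to V/L\otimes\Omega$ is an isomorphism. We call $L$ the \emph{Hodge line}; it is a theta characteristic. For a given $L$ opers exist, and their isomorphism classes form a torsor under $H^0(\Omega^{\otimes 2})$. This group acts by adding sections of $\Hom(V/L,L)\otimes\Omega$ to $\nabla$. The automorphisms of an oper are scalars. See \cite[Ch.~I, \S2]{Mo1}.

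We write $T$ for the relative tangent sheaf and $\End^0$ for traceless endomorphisms. For an oper $V$ we denote by
$$
\pi:H^1(\End^0V)\longrightarrow H^1(\Hom(L,V/L))=H^1(T)
$$
the natural projection.

Let $X,Y$ be curves over a $p$-complete, $p$-torsion free noetherian ring, viewed as formal schemes. Suppose that $Y_1=X_1^{(q)}$, and let $F:X_1\to Y_1$ be the relative $q$-Frobenius. An oper $V$ on $Y$ has a crystalline pull-back $F^*V$, which is a flat bundle on $X$. Put
$$
\sF_q(V)=\ker\bigl(F^*V\to F^*(V/L)|_{X_1}\bigr),\qquad H(V)=\sF_q(V)|_{X_1}.
$$
As $dF=0$, these are flat bundles, and they have trivial determinant. For $q=p$ this is the inverse Cartier transform of \cite[\S4]{LSZ}, applied to $Gr(V)$.

We need its local description. Cover $Y$ by affine opens with coordinates $z_i$ and bases $(e_1,e_2)$ of $V$, where $e_1$ spans $L$. Choose local liftings $F_i$ of $F$. The lattice $V^\sharp=L+pV$ has the basis $(e_1,pe_2)$. On the $j$-th chart put $P_\nu=(p\nabla_{\partial/\partial z_j})^\nu/\nu!$. Then $P_1$ preserves $V^\sharp$ and induces $\theta$ on $V^\sharp/p=(L\oplus L^{-1})|_{Y_1}$. Since $p$ is odd,
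\begin{equation}\label{small}
P_\nu V^\sharp\subset (p^{\nu-1}/\nu!)\,V^\sharp\subset pV^\sharp\qquad(\nu\geq2).
\end{equation}
The bundle $\sF_q(V)$ is glued from the $F_i^*V^\sharp$ by the Taylor formula
\begin{equation}\label{taylor}
F_i^*e\longmapsto\sum_{\nu\geq0}u_{ij}^\nu\,F_j^*(P_\nu e),\qquad u_{ij}=\frac{F_i^*z_j-F_j^*z_j}{p}.
\end{equation}
Its connection sends $F_j^*e$ to $F_j^*(P_1e)\otimes d(F_j^*z_j)/p$.

\begin{lemma}\label{variation}
Notation as above, and let $n\geq1$.
\begin{itemize}
\item[(i)] $H(V)$ is an extension of $F^*L$ by $F^*L^{-1}$. Its class in $H^1(F^*T)$ is the obstruction to lifting $F$ modulo $p^2$. As a flat bundle, $H(V)$ depends only on $Y_2$ and $L$.
\item[(ii)] Adding an element of $p^nH^0(\Omega^{\otimes2})$ to $\nabla$ does not change $\sF_q(V)$ modulo $p^{n+1}$.
\item[(iii)] Let $(Y',V')$ agree with $(Y,V)$ modulo $p^n$, and let $Y'_{n+1}$ differ from $Y_{n+1}$ by $\xi=(\xi_{ij})\in H^1(Y_1,T)$. Modulo $p^n$, one obtains $\sF_q(V')$ from $\sF_q(V)$ by multiplying the gluing maps by $1+p^{n-1}F^*(\theta_{\xi_{ij}})$.
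\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{small}, the map \eqref{taylor} reduces to $1+u_{ij}F^*\theta$. This map and the connection depend only on the $F_i$ modulo $p^2$. The lifting $X$ plays no role: since $dF=0$, composing $F_i$ with an automorphism congruent to $1$ modulo $p$ does not change it modulo $p^2$.

(ii) The change in $P_1$ has image in $p^{n+1}L$. For $\nu\geq2$, the change in $P_\nu$ has image in $(p^{\nu+n}/\nu!)V\subset p^{n+1}V^\sharp$.

(iii) Identify the charts of $Y$ and $Y'$, with their coordinates and bases, compatibly with the given identification modulo $p^n$. Use the same $F_i$ for both. In the bases $(e_1,pe_2)$, the triangular transition matrices and the matrices of the $P_\nu$ agree modulo $p^n$. The only other change is that $u_{ij}$ increases by $p^{n-1}F^*(\xi_{ij}z_j)$ modulo $p^n$. By \eqref{small} this affects only the term $\nu=1$ of \eqref{taylor}.
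\end{proof}

For $H=H(V)$ and $\xi\in H^1(Y_1,T)$, let $H_\xi$ be the flat bundle obtained by multiplying the gluing maps of $H$ by $1+F^*(\theta_{\xi_{ij}})$. This is an algebraic family over the affine space $H^1(Y_1,T)$. By (iii) with $n=1$, its members are the bundles attached to the various liftings $Y_2$. Its derivative at $\xi$ is the linear map
$$
\iota:H^1(Y_1,T)\longrightarrow H^1(X_1,\End^0H_\xi),\qquad \eta\longmapsto F^*(\theta_\eta).
$$

Now let $X$ be a curve over a field $\kappa$ of characteristic $p$, and let $X_\ep$ be a deformation over the dual numbers $\kappa[\ep]$, with class $v\in H^1(T)$. Its Frobenius twist $X_\ep^{(q)}$ is the constant deformation of $X^{(q)}$.

\begin{lemma}\label{isomon}
\begin{itemize}
\item[(i)] Let $B$ be a bundle on $X^{(q)}$ such that $F^*B$, with its canonical connection, is an oper. Let $B_\ep$ be a deformation of $B$ with class $b\in H^1(\End^0B)$. If the Hodge line extends to $F^*B_\ep$ on $X_\ep$, then $v=\pm\pi(F^*b)$.
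\item[(ii)] Let $\kappa$ be perfect, and let $V$ be an oper on a lifting $Y/W(\kappa)$ of $X^{(q)}$ such that $H(V)$ is an oper. Let $V[\ep]$ be its constant deformation on $Y[\ep]$. If the Hodge line extends to the bundle $H(V[\ep])$ on $X_\ep$, then $v=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The curve $X_\ep$ is glued from constant charts by automorphisms $1+\ep v_{ij}$. On each chart $F$ is independent of $\ep$, and in (ii) we choose $F_i$ independent of $\ep$ as well. The pulled back bundle is then glued from constant pieces by $1+\ep(\nabla_{v_{ij}}+F^*b_{ij})$, where $b=0$ in (ii). The obstruction to extending the Hodge line is the component of this cocycle in $\Hom(L,L^{-1})=T$. The component of $\nabla_{v_{ij}}$ is $v_{ij}$.
\end{proof}

\section{Canonical liftings in mixed characteristic}

Let $A$ be the $p$-adic completion of the ring of an affine scheme \'etale over $\sM_g\otimes\Z_p$, and let $\sX/A$ be the associated curve. Suppose that $A/p$ is a domain, that $A$ has \'etale coordinates $t=(t_1,\dots,t_m)$, and that $\sX$ has a theta characteristic $L$.

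A \emph{$q$-Frobenius lifting} is a ring endomorphism $\Phi$ of $A$ with $\Phi(a)\equiv a^q$ modulo $p$. An oper $V$ on $\sX$ with Hodge line $L$ gives an oper $V^\Phi$ on the base change $\sX^\Phi$. By Lemma \ref{variation}(i), the flat bundle $H_\Phi=H(V^\Phi)$ on $\sX_1$ depends only on $\Phi$ modulo $p^2$.

\begin{definition}
The lifting $\Phi$ is \emph{ordinary} if $H_\Phi$ is an oper with Hodge line isomorphic to $L$, and
$$
\pi\circ\iota:H^1(\sX_1^{(q)},T)\longrightarrow H^1(\sX_1,T)
$$
is an isomorphism of $A/p$-modules.
\end{definition}

\begin{proposition}\label{lift}
An ordinary lifting can be changed, without changing it modulo $p^2$, into a lifting $\Phi$ for which there is an oper $V$ on $\sX$ with Hodge line $L$ and $\sF_q(V^\Phi)\cong V$ as flat bundles.
\end{proposition}

\begin{proof}
Start with an oper $V$ which lifts $H_\Phi$. Suppose that $\sF_q(V^\Phi)\cong V$ modulo $p^n$ for some $n\geq1$. The obstruction to lifting the Hodge line to $\sF_q(V^\Phi)$ modulo $p^{n+1}$ lies in $H^1(\sX_1,T)$.

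Change $\Phi$ by a multiple of $p^{n+1}$. Since $A$ is \'etale over $\sM_g$, we can thereby move $\sX^\Phi_{n+2}$ by an arbitrary class $\xi\in H^1(\sX_1^{(q)},T)$. By Lemma \ref{variation}(iii), $\sF_q(V^\Phi)$ is unchanged modulo $p^n$, and the obstruction changes by $\pm\pi\iota(\xi)$. So we can make the obstruction vanish.

Now $\sF_q(V^\Phi)$ is an oper modulo $p^{n+1}$. Its Hodge line is $L$, because theta characteristics lift uniquely. It is therefore isomorphic modulo $p^{n+1}$ to an oper obtained from $V$ by adding an element of $p^nH^0(\Omega^{\otimes2})$. Replace $V$ by this oper. By Lemma \ref{variation}(ii) we get $\sF_q(V^\Phi)\cong V$ modulo $p^{n+1}$. After multiplication by a scalar, this isomorphism lifts the previous one. We conclude by passing to the limit.
\end{proof}

Fix $(\Phi,V)$ as in the proposition. Let $R$ be a perfect $\F_p$-algebra and $\sigma$ the Frobenius of $W(R)$. Each homomorphism $A/p\to R$ has a unique lifting
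$$
x:A\to W(R)\quad\text{with}\quad x\circ\Phi=\sigma^f\circ x,
$$
because $x\mapsto\sigma^{-f}\circ x\circ\Phi$ is a contraction on the set of liftings. We call $x$ a \emph{canonical point}.

\begin{proposition}\label{points}
If $x:A\to W$ is a canonical point, then $X=\sX\otimes_{A,x}W$ is uniformized, with coefficients $W(\F_q)$.
\end{proposition}

\begin{proof}
Write again $V$ for the oper on $X$. Then $\sF_q(V^{\sigma^f})\cong V$. Let $F$ now be the $p$-Frobenius, and put
$$
V_0=\sF_p(V^\sigma),\qquad V_i=F^*(V_{i-1}^\sigma)\quad(1\leq i\leq f-1).
$$
Crystalline pull-back by Frobenius is exact and transitive, so $V_{f-1}=\sF_q(V^{\sigma^f})\cong V$. Give $V_{f-1}$ the filtration $Fil^1=L$, and give the other $V_i$ the filtration $Fil^1=0$. On $\bigoplus_iV_i$ define a Frobenius by the identity maps $F^*V_{i-1}^\sigma\to V_i$ and the map $p:F^*V^\sigma\to V_0$. It is horizontal, and it is strongly divisible by the definition of $V_0$.

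We obtain a Fontaine module of weights $0,1$. Let $a\in W(\F_q)$ act on $V_i$ by $\sigma^{i+1}(a)$. The summand on which this action is the standard one is $V$, and $Gr(V)$ is the uniformizing Higgs bundle.
\end{proof}

The corresponding Higgs-de Rham flow is
$$
(E,\theta)\longmapsto(V_0,0)\longmapsto\cdots\longmapsto(V_{f-2},0)\longmapsto(E,\theta).
$$
Only one of its $f$ filtrations is nontrivial, which is why the $m$ moduli of the curve suffice to remove the obstruction.

\begin{lemma}\label{jacobian}
If $\Phi$ is ordinary, the matrix $J=p^{-1}(\partial\Phi(t_i)/\partial t_j)$ is invertible modulo $p$.
\end{lemma}

\begin{proof}
Suppose that $J$ kills a tangent vector $v$ at a $k$-point. Lift the point and the vector to a homomorphism $y:A\to W[\ep]$. Then $y\circ\Phi$ has values in $W_2$ modulo $p^2$. So the pull-back of $\sX^\Phi$ by $y$ is constant modulo $p^2$. By Lemma \ref{variation}(i), the pull-back of $H_\Phi$ to $k[\ep]$ is the bundle considered in Lemma \ref{isomon}(ii). It has a Hodge line, because $H_\Phi$ does. Hence the Kodaira-Spencer class of $v$ vanishes, and $v=0$.
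\end{proof}

\section{Ordinary Frobenius liftings of large period}

We now show that ordinary liftings exist. We first prove that a general stable bundle is an inverse Cartier transform of the uniformizing Higgs bundle. We then find such a general bundle whose iterated Frobenius pull-back is an oper.

Choose a connected trivalent graph of genus $g$ without loops. Let $C_0$ be the stable curve over $k$ with this dual graph. Its components are projective lines with three nodes each. Let $\sC/W[[y_1,\dots,y_m]]$ be its universal deformation, with local equation $zw=y_e$ at the $e$-th node.

Let $\kappa$ be the completion of the fraction field of $k[[y_1,\dots,y_m]]$ for the order of vanishing at the origin, and put $X=\sC\otimes\kappa$. The $y_e$ form a $p$-basis of $\kappa$, and the Kodaira-Spencer map
\begin{equation}\label{KS}
\mathrm{ks}:\mathrm{Der}(\kappa)\longrightarrow H^1(X,T)
\end{equation}
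is bijective. The curve $X$ has split totally degenerate reduction. By Mumford \cite{Mu}, it is the quotient of an open set $\mathcal U\subset\mathbb P^{1,\rm an}_\kappa$ by a free Schottky group $\Gamma\subset\mathrm{PGL}_2(\kappa)$. After a finite separable extension of $\kappa$, which preserves these facts, we lift $\Gamma$ to $\SL_2(\kappa)$. The trivial flat bundle $\mathcal U\times\kappa^2$ with its tautological line descends to an oper on $X$. We call it the \emph{Schottky oper}, and we let $L$ be its Hodge line.

Let $\mathcal B$ be the moduli space of stable rank two bundles with trivial determinant on $X$. It is smooth and geometrically irreducible of dimension $m$.

\begin{proposition}\label{first}
There is a dense open subset $\mathcal B^\circ\subset\mathcal B$ with the following property. Over any algebraically closed extension $\kappa'$ of $\kappa$, each bundle in $\mathcal B^\circ$ is isomorphic to $H(V)$ for an oper $V$ on some lifting of $X^{(p)}$ to $W(\kappa')$, with Hodge line lifting $L^{(p)}$, such that $\iota$ is bijective.
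\end{proposition}

\begin{proof}
We degenerate to $C_0$, as is done for other purposes in \cite{Mo1} and \cite{LSYZ}.

{\itshape Step 1. The family.} Let $\omega$ be the relative dualizing sheaf. Lift Frobenius to the base by $y_e\mapsto y_e^p$. The relative Frobenius of $\sC_1$ lifts locally as a logarithmic morphism, at the nodes by $(z,w)\mapsto(z^p,w^p)$. Let $o\in H^1(\sC_1,\omega^{-p})$ be the obstruction to a global lifting modulo $p^2$. For $\xi\in H^1(\sC_1^{(p)},\omega^{-1})$ let
$$
0\to\omega^{-p}\to G_\xi\to\sO\to0
$$
be the extension with class $o+F^*\xi$. This is a family over an affine $m$-space over $k[[y]]$, and its derivative $\iota$ is defined as in \S2. By Lemma \ref{variation}, over $\kappa'$ the bundles $G_\xi\otimes L^p$ are the $H(V)$ of the statement.

It suffices to find one $\xi$ on $C_0$ for which $H^0(\End^0G_\xi)=0$ and $\iota$ is injective. Indeed, $\iota$ is then bijective by Riemann-Roch. The two conditions together are open, so they hold for general $\xi$ on $X$. At such $\xi$ the map to the stack of $\SL_2$-bundles is smooth. This stack is irreducible, so the image contains a dense open set of stable bundles.

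{\itshape Step 2. One component.} On each component $P$ of $C_0$ we have $\omega^{-1}=\sO(-1)$. Hence $H^1(C_0,\omega^{-1})$ is the sum of the fibers of $\omega^{-1}$ at the nodes. Varying $\xi$ leaves $G=G_\xi|_P$ fixed, and changes the gluing at each node by an arbitrary element of $1+\Hom(\sO,\omega^{-p})$.

The formula of \S2 gives a logarithmic connection on $G$. Its three residues and its $p$-curvature are nonzero and nilpotent, with kernel $\omega^{-p}$. In particular, $\omega^{-p}$ is the only horizontal line subbundle. Write $G=\sO(a)\oplus\sO(b)$ with $a+b=-p$ and $a>b$. Since $a>-p$, the second fundamental form $\sO(a)\to\sO(b+1)$ is nonzero. So $a=b+1$ and this form is an isomorphism. Thus $\sO(a)$ is transverse to $\omega^{-p}$ at each node.

At a node $x$, let $e^+\in\sO(a)_x$ lift $1\in\sO$, and put $e^-=\Res_x(e^+)$. A traceless endomorphism $\varphi$ of $G$ acts on $\sO(a)$ by a scalar $\lambda_P$, and
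$$
\varphi(e^-)=\alpha_xe^+-\lambda_Pe^-,\qquad\alpha_x=\mathrm{tr}(\Res_x\circ\varphi).
$$
We claim that
\begin{equation}\label{residue}
\sum_{x\in P}\alpha_x=-\lambda_P.
\end{equation}
For $\varphi=\mathrm{diag}(1,-1)$ this holds because the connections induced on $\sO(a)$ and $\sO(b)$ have residue sums $-a$ and $-b$. For nilpotent $\varphi$, apply the residue theorem to the composite of $\varphi$ with the second fundamental form.

{\itshape Step 3. Gluing.} At a node joining $x\in P$ to $x'\in P'$ the gluing reads
$$
e^-=-e'^-,\qquad e^+=e'^++\zeta_x e'^-.
$$
Here $\zeta_x=\zeta_{x'}$, and these $m$ numbers can be chosen freely by varying $\xi$. Both assertions of Step 1 follow once we show that a collection $(\varphi_P)$ of traceless endomorphisms vanishes if it matches at the nodes modulo $\Hom(\sO,\omega^{-p})$.

Such a matching means $\varphi_P(e^-)=\varphi_{P'}(e^-)$, that is,
$$
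\alpha_{x'}=-\alpha_x,\qquad\lambda_{P'}=\lambda_P+\zeta_x\alpha_x .
$$
With \eqref{residue} this gives, for every $P$,
$$
\lambda_P+\sum_{x\in P}\zeta_x^{-1}(\lambda_{P'}-\lambda_P)=0 .
$$
The determinant of this system is a polynomial in the $\zeta_x^{-1}$ with constant term $1$. So for general $\xi$ all $\lambda_P$ and $\alpha_x$ vanish. Then $\varphi_P$ is a section of $\sO(1)$ with three zeros, and $\varphi_P=0$.
\end{proof}

\begin{proposition}\label{second}
For every sufficiently large $N$ there is a bundle $B\in\mathcal B^\circ(\bar\kappa)$ whose pull-back by the $N$-th power of the absolute Frobenius is the Schottky oper, and for which
$$
\pi\circ F^{N*}:H^1(\End^0B)\longrightarrow H^1(T)
$$
is bijective.
\end{proposition}

\begin{proof}
Put $r=p^N$ with $N\geq1$. The curve $X^{(r)}$ is the quotient of $\mathcal U^{(r)}$ by $\Gamma$, acting through its Frobenius twist. Following \cite{Gi}, put $B'=(\mathcal U^{(r)}\times\kappa^2)/\Gamma$, where $\Gamma$ acts on $\kappa^2$ without a twist. The pull-back $F^*B'$ by the relative $r$-Frobenius, with its canonical connection, is the Schottky oper. A horizontal line subbundle of an oper maps nontrivially to $L^{-1}$, so it has negative degree. Hence $B'$ is geometrically stable. Let $B$ be the bundle on $X\otimes\kappa^{1/r}$ whose Frobenius twist is $B'$.

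The essential point is that $B'$ and the Hodge line are defined over $\kappa$. Let $\partial$ be a derivation of $\kappa$. Base change by $1+\ep\partial:\kappa\to\kappa[\ep]$ deforms $X$ by $\mathrm{ks}(\partial)$, deforms $B'$ by a class $b(\partial)$, and extends the Hodge line. Lemma \ref{isomon}(i) gives
$$
\mathrm{ks}(\partial)=\pm\pi(F^*b(\partial)).
$$
By \eqref{KS}, $\pi\circ F^*$ is surjective, hence bijective, and $\partial\mapsto b(\partial)$ is injective.

It remains to see that $B\in\mathcal B^\circ$. Let $\kappa_B\subset\kappa^{1/r}$ be the residue field of the point $B$ of $\mathcal B$. A derivation which kills $\kappa_B^{\,r}$ does not move the moduli point of $B'$. It thus has $b(\partial)=0$, and is zero. Therefore $\kappa=\kappa_B^{\,r}\kappa^p$. Iterating gives $\kappa=\kappa_B^{\,r}\kappa^r=\kappa_B^{\,r}$. So $\kappa_B=\kappa^{1/r}$, which has degree $r^m$ over $\kappa$.

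On the other hand, $\mathcal B\setminus\mathcal B^\circ$ has dimension at most $m-1$. By Noether normalization there is a constant $c$ such that the residue field of each of its closed points has degree at most $c$ over a subfield generated over $\kappa$ by $m-1$ elements. If $B$ is such a point, then $r^m\leq c\,r^{m-1}$. This fails for large $N$.
\end{proof}

\begin{theorem}\label{ordinary}
Let $M$ be an affine scheme \'etale over $\sM_g\otimes\Z_p$, with integral special fiber and with \'etale coordinates. For every sufficiently large $f$, some ring $A$ as in \S3, obtained from an \'etale $M$-scheme, has an ordinary $p^f$-Frobenius lifting.
\end{theorem}

\begin{proof}
Let $\kappa_0$ be the function field of $M_1$. Since $\sM_g\otimes\F_p$ is irreducible \cite{DM}, the curve over $\kappa_0$ and the curve $X$ become isomorphic over a common algebraically closed extension $\kappa'$. After an \'etale base change, $L$ comes from a theta characteristic over $M$.

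Put $f=N+1$, and take $B$ from Proposition \ref{second}. By Proposition \ref{first}, $B=H(V)$ for an oper $V$ on a lifting $Y/W(\kappa')$ of $X^{(p)}$, with $\iota$ bijective. The curve $Y^{\sigma^N}$ lifts $X^{(q)}$. By transitivity of pull-back, $H(V^{\sigma^N})=F^{N*}B$. This is an oper with Hodge line $L$, and its map $\pi\circ\iota$ is bijective.

Choose any $q$-Frobenius lifting $\Phi_0$ on the completion of $M$. Consider the $\kappa_0$-scheme of pairs consisting of a class $\xi$ and a line subbundle of degree $g-1$ of $(H_{\Phi_0})_\xi$. We have just found a $\kappa'$-point of it. As $H^0(T)=0$, the tangent space at this point is $\ker(\pi\circ\iota)=0$. So the point is defined over a finite separable extension of $\kappa_0$.

Spread it out over an \'etale $M_1$-scheme, shrink until the conditions of ordinariness hold everywhere, and lift this scheme to obtain $A$. The lifting $\Phi_0$ extends to $A$. Changing it modulo $p^2$ by $\xi$ gives an ordinary lifting, by Lemma \ref{variation}(iii).
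\end{proof}

\section{Density of uniformized curves over a truncated Witt ring}

\begin{theorem}\label{density}
Let $M$ be of finite type and \'etale over $\sM_g\otimes\Z_p$, and let $n\geq1$. Consider the points of $M$ over finite unramified extensions of $\Z_p$ whose curves are uniformized over $W(\bar\F_p)$. Their image in $J_n(M)$ is Zariski dense.
\end{theorem}

\begin{proof}
We may assume that $M$ is as in Theorem \ref{ordinary}, with coordinates $t$. For a point $x$ of $M$ with values in the Witt vectors of a perfect ring, write
$$
x(t)=\sum_{j\geq0}p^j[\tau_j],
$$
where each $\tau_j$ is an $m$-tuple. Then $J_n(M)=M_1\times\mathbb A^{(n-1)m}$, with the $\tau_j^{p^j}$ as coordinates on the second factor. Let $Q$ be a nonzero function on $J_n(M)$. We regard it as a polynomial in $\tau_1,\dots,\tau_{n-1}$ over the ring of $M_1$. We must find a point as in the statement at which $Q\neq0$.

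Take $f\geq\max(n,2)$ so large that Theorem \ref{ordinary} applies and $q>\deg Q$. Let $(A,\Phi)$ be given by that theorem and Proposition \ref{lift}. Let $\kappa_0$ be the fraction field of $A/p$, and let $x$ be the canonical point with values in the Witt vectors of its perfection. Put $\kappa_j=\kappa_0(\tau_1,\dots,\tau_j)$. We claim that for $1\leq j\leq n-1$,
\begin{equation}\label{tower}
\tau_j^{\,q}\ \text{is a $p$-basis of}\ \kappa_{j-1}.
\end{equation}
This implies that $\kappa_j=\kappa_{j-1}^{1/q}$ and that $\tau_j$ is a $p$-basis of $\kappa_j$.

Write $\Phi(t)=t^q+pb$. Since $f\geq2$, the matrix $\partial b/\partial t$ agrees modulo $p$ with the invertible matrix $J$ of Lemma \ref{jacobian}. We have $x(t)^q\equiv[\tau_0^q]$ modulo $p^{f+1}$. So the equation $\sigma^f\circ x=x\circ\Phi$ gives
\begin{equation}\label{digits}
\sum_{j\geq0}p^j[\tau_{j+1}^{\,q}]\equiv x(b)\pmod{p^f}.
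\end{equation}
In particular $\tau_1^q$ is the reduction of $b$. Its differential is $J\,dt$, which proves \eqref{tower} for $j=1$.

Suppose \eqref{tower} is known up to $j$, where $1\leq j\leq n-2$. Let $x_j$ be the point with the same reduction as $x$ and with $x_j(t)=\sum_{i<j}p^i[\tau_i]$. Taylor's formula gives
$$
x(b)\equiv x_j(b)+p^j[J\tau_j]\pmod{p^{j+1}} .
$$
By \eqref{digits},
$$
\tau_{j+1}^{\,q}=J\tau_j+c_j,
$$
where $c_j$ is the $j$-th Teichm\"uller digit of $x_j(b)$. The coordinates $x_j(t)$ lie in $W(\kappa_{j-1})$. By \'etaleness, $x_j$ has values in $W_{j+1}(\kappa_{j-1})$ modulo $p^{j+1}$. Hence $c_j\in\kappa_{j-1}^{1/p^j}$, and this field lies in $\kappa_j^{\,p}$ because $j<f$. Therefore $\tau_{j+1}^{\,q}$ lies in $\kappa_j$ and has differential $J\,d\tau_j$ there. This proves the claim.

By \eqref{tower}, the monomials in $\tau_1,\dots,\tau_{n-1}$ with all exponents less than $q$ are linearly independent over $\kappa_0$. So $Q(x)\neq0$. The point $x$ is already defined over the Witt vectors of the perfection of $A/p$. Choose a closed point of $A/p$ at which $Q(x)$ does not vanish. Its residue field is finite, and $x$ specializes to its canonical point. Proposition \ref{points} finishes the proof.
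\end{proof}

\section{Higgs bundles with non-maximal Higgs field}

We obtain the other components by attaching handles to a uniformized curve. This imitates the usual construction of real surface group representations of non-maximal Euler class. It is convenient to work with $p$-divisible groups.

Let $f\geq2$ and $O=W(\F_q)$. By an \emph{$O$-module} over a $W_n$-scheme we mean a $p$-divisible group $G$ of height $2f$ and dimension one, with an action of $O$ which induces the standard action on the Lie algebra. Let $V$ be the standard summand of its contravariant Dieudonn\'e crystal. It has rank two and contains the Hodge line $\omega_G$. Put $N=\Hom(V/\omega_G,\omega_G)$, and write $\theta:N\to\Omega$ for the Kodaira-Spencer map. We use the following standard facts; see \cite{Me}, \cite{Ka}, \cite{GH}.

\begin{itemize}
\item[(a)] Along a thickening with square zero ideal $I$, the local liftings of $G$ form a torsor under $N^{-1}\otimes I$, and they have no nontrivial automorphisms. Infinitesimal automorphisms of the thickening act through $\theta$.
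\item[(b)] In characteristic $p$, the Hasse invariant is a section $h$ of $\omega_G^{q-1}$. At a zero of $h$, called a supersingular point, it is a coordinate on the universal deformation. Moreover $(\det V)^{q-1}$ is trivialized by $p^{-1}$ times the $q$-Frobenius of the crystal $\det V$. Thus $h^2$ is a section of $N^{q-1}$.
\item[(c)] At any other $k$-point, $G$ is the product of the Lubin-Tate group and $O[1/p]/O$. Its deformations are extensions of the second factor by the first, and they are classified by a point $s$ of the Lubin-Tate group. We use the coordinate whose logarithm is $\sum_i s^{q^i}/p^i$. Then $\F_q^\times\subset O^\times$ acts on $s$ by scaling, and modulo $p$ the invariant differential is $ds$, because $f\geq 2$. On the universal deformation in characteristic $p$, the two factors give a basis of $N$ in which $h^2$ is constant and $\theta$ is a nonzero constant multiple of $ds$.
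\end{itemize}

An $O$-module on a curve $X/k$ with $\theta\neq0$ and $\deg\omega_G=d$ gives a point $(X,D)$ of $\sP_{g,d}(k)$, where $D$ is the divisor of $\theta$.

\begin{lemma}\label{poles}
In this situation let $z$ be a separating rational function on $X$. Let $x\notin D$ be a non-supersingular point at which $z$ is regular and \'etale, and let $s_x\in\hat\sO_{X,x}$ be the parameter in {\rm(c)}. Put
$$
c(x)=\frac{d^2s_x/dz^2}{ds_x/dz}(x).
$$
Then $c$ is a rational function on $X$. It has at least $(q-1)d-b_0$ distinct poles, where $b_0$ depends only on $g$ and $\deg z$.
\end{lemma}

\begin{proof}
Put $\varpi=\theta^{q-1}(h^2)\in H^0(\Omega^{\otimes(q-1)})$. By (c), $\varpi$ is a constant multiple of $(ds_x)^{q-1}$ in $\hat\sO_{X,x}$. Hence $c$ is minus the logarithmic derivative of $\varpi/dz^{q-1}$ with respect to $z$.

The section $h$ has $(q-1)d$ zeros. By (b), its order at any point is at most one more than the order of $\theta$. So it has at least $(q-1)d-2\deg D$ zeros outside $D$, all simple. These are double zeros of $\varpi$. Since $p$ is odd, they are poles of $c$ wherever $z$ is regular and \'etale.
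\end{proof}

\begin{proposition}\label{handles}
Let $k$ be uncountable, $1\leq d\leq g-1$ and $f_0\geq2$. The points given by $O$-modules with $f\geq f_0$ are Zariski dense in $\sP_{g,d}\otimes k$.
\end{proposition}

\begin{proof}
Fix $d$ and use induction on $g$, for all $f_0$ at once. If $g=d+1$, then $\sP_{g,d}=\sM_g$. The module $\bigoplus V_i$ in Proposition \ref{points} is a Dieudonn\'e crystal on $X_1$. On a smooth variety over $k$ every Dieudonn\'e crystal comes from a $p$-divisible group, functorially \cite{dJ}. So Theorem \ref{ordinary} and Proposition \ref{lift} settle this case.

Assume the statement for $g$. Let $Z$ be a proper closed substack of $\sP_{g+1,d}\otimes k$. We construct a point outside $Z$.

{\itshape Step 1. The boundary.} Embed $\sP_{g+1,d}$ in the stack of stable curves with an effective Cartier divisor. Let $\mathcal S$ be the locus of pairs $(X',D+D')$ of the following form. The curve $X'$ is obtained from $(X,D)\in\sP_{g,d}$ by identifying two points $x,y\notin D$, and $D'$ has length two and is supported at the node.

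Write the versal deformation of the node as $zw=t$. Divisors near $D'$ have a unique equation
$$
z-uw+\beta=0,\qquad u\neq0 .
$$
So the ambient stack is smooth along $\mathcal S$, and $\mathcal S$ is given by $t=\beta=0$. Blow up $\mathcal S$. Over a given $(X,D)$, an open part of the exceptional divisor has the coordinates $(x,y,u,\lambda)$, where $\lambda=\beta/t$.

We normalize $z$ and $w$ as follows. Choose a separating rational function $z_0$ on the curve over the generic point of a chart of $\sP_{g,d}$, and spread it out. Require that $z=z_0-z_0(x)$ and $w=z_0-z_0(y)$ on the two branches of $X'$. This can be arranged by multiplying $z$ and $w$ by units whose product is a function on the base. Two such choices differ by units which equal $1$ on $X'$, and these do not affect $u$ or $\lambda$. So $u$ and $\lambda$ are well-defined rational coordinates.

The strict transform of the closure of $Z$ does not contain the exceptional divisor. On it, it therefore satisfies a nontrivial equation
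\begin{equation}\label{relation}
R(x,y,u,\lambda)=0,
\end{equation}
where $R$ is a polynomial in $u,\lambda$ with coefficients rational on $X\times X$. For $(X,D)$ in a dense open subset $U$ of $\sP_{g,d}$, the polynomial $R$ specializes to a nonzero polynomial. Its degree and the degrees of its coefficients are bounded independently of $(X,D)$.

{\itshape Step 2. Smoothing.} By induction there is an $O$-module $G$ with $(X,D)\in U$ and with $f\geq f_0$ as large as we wish. Take general points $x,y\in X$. Gluing along an isomorphism $G_x\cong G_y$ gives an $O$-module on $X'$.

Deform $X'$ over $k[[t]]$ order by order, smoothing the node to first order. By (a), the obstruction to extending the $O$-module at each step lies in $H^1(X',N^{-1})$. The map $\mathcal Hom(\Omega_{X'},\sO)\to N^{-1}$ has torsion cokernel, so it is surjective on $H^1$. Hence a locally trivial change of the deformation removes the obstruction. By Grothendieck's existence theorem we obtain a stable curve over $k[[t]]$ with an $O$-module. Its generic fiber is smooth of genus $g+1$. After rescaling $t$, the node has the equation $zw=t$ with $z,w$ normalized as above.

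{\itshape Step 3. The two new zeros.} At the node the $O$-module is given by a parameter
$$
s=s_0+\sum_{i\geq1}a_iz^i+\sum_{i\geq1}b_iw^i,\qquad s_0,a_i,b_i\in k[[t]].
$$
For $t=0$ the two series are $s_x$ and $s_y$. By (c), the divisor of $\theta$, viewed as a map to the dualizing sheaf, is given there by
$$
(z\partial_z-w\partial_w)s=a_1z+2a_2z^2+\cdots-b_1w-2b_2w^2-\cdots=0 .
$$
As $a_1$ and $b_1$ are units, this divisor has an equation $z-uw+\beta=0$ with $u\equiv b_1/a_1$ and $\beta\equiv0$ modulo $t$. Its coordinate ring has the basis $1,w$ over $k[[t]]$. In this ring
$$
z=uw-\beta,\qquad z^2=ut-\beta z,\qquad w^2=(t+\beta w)/u .
$$
The coefficient of $1$ in $z^i$ and in $w^i$ is divisible by $t^2$ for $i\geq3$. Taking the coefficient of $1$ in the equation of the divisor gives
$$
-a_1\beta+2a_2ut-2b_2t/u\equiv0\pmod{t^2}.
$$
So our arc meets the exceptional divisor at a point with
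$$
\lambda=c(x)u-c(y).
$$
Changing the gluing by $\F_q^\times$ scales $s_y$. This leaves $c(y)$ fixed and gives $q-1$ distinct values of $u$.

{\itshape Step 4. Conclusion.} Suppose the generic points of all these arcs lie in $Z$. Then \eqref{relation} holds at the points just found. If $q-1$ exceeds the degree of $R$, it follows that
$$
R\bigl(x,y,u,c(x)u-c(y)\bigr)=0
$$
identically. Fix general values of $y$ and $u$. Then $c$ is a root of a nonzero polynomial over $k(X)$ of bounded degree, whose coefficients have bounded degrees. So the number of poles of $c$ is bounded independently of $q$. For large $q$ this contradicts Lemma \ref{poles}.

We obtain a point outside $Z$ over $k((t))$. The curve, the $O$-module and $Z$ are defined over a countable field. Since $k$ is uncountable, this field embeds into $k$ over a field of definition of $Z$. This gives the required $k$-point.
\end{proof}

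\begin{theorem}\label{alltypes}
Let $k$ be uncountable and $1\leq d\leq g-1$. A Zariski dense set of points of $\sP_{g,d}(k)$ lifts to points of $\sP_{g,d}(W)$ given by crystalline Higgs bundles. The representations $\pi_1(X_K)\to\GL_2(W(\F_q))$ can be taken to be Tate modules of $p$-divisible groups on $X$.
\end{theorem}

\begin{proof}
Take a curve with an $O$-module from Proposition \ref{handles}. Since $\theta\neq0$, the map $H^1(T)\to H^1(N^{-1})$ is surjective. By (a), at each step from $W_n$ to $W_{n+1}$ we can choose the lifting of the curve so that the $O$-module lifts. In the limit we get a $p$-divisible group with an action of $O$ on a curve $X/W$. Its filtered Dieudonn\'e crystal is a Fontaine module. The standard summand has the graded Higgs bundle $(\omega_G\oplus V/\omega_G,\theta)$, whose divisor lifts $D$.
\end{proof}

\section{Very general liftings}

Let $X_1$ be a curve over a finite field. The generic fiber $\mathfrak D$ of its universal deformation space is an open polydisc of dimension $m$. A point of $\mathfrak D$ over a finite extension $K'\subset\bar\Q_p$ of $\Q_p$ is a lifting $X$ over the integers of $K'$.

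A crystalline representation $\pi_1(X_{K'})\to\GL_r(\bar\Q_p)$ gives a convergent $F$-isocrystal of rank $r$ on the special fiber, with coefficients in $\bar\Q_p$. It also gives a Griffiths transverse filtration on the value $V$ of this isocrystal on $X\otimes\bar\Q_p$. The graded Higgs bundle of the representation is $Gr(V)$. We use two known results.

\begin{itemize}
\item[(1)] On a curve over a finite field there are only finitely many irreducible convergent $\bar\Q_p$-$F$-isocrystals of a given rank, up to constant twist. This follows from the Langlands correspondence of Abe \cite{Abe} and the finiteness, up to twist, of the everywhere unramified cuspidal representations of $\GL_r$.
\item[(2)] On a complex curve of genus $g$, the isomonodromic deformation of an irreducible flat bundle of rank $<2\sqrt{g+1}$ to an analytically general nearby curve is a semistable vector bundle (Landesman-Litt \cite[\S1.3]{LL}).
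\end{itemize}

\begin{theorem}\label{general}
There is a countable union $Z$ of nowhere dense closed analytic subsets of $\mathfrak D$ with the following property. If $X$ lies outside $Z$ and $r<2\sqrt{g+1}$, then for every crystalline representation of rank $r$ the vector bundle $V$ is semistable. In particular, if $Gr(V)$ is stable, its Higgs field is zero.
\end{theorem}

\begin{proof}
Consider the irreducible $F$-isocrystals of rank $<2\sqrt{g+1}$ on $X_1$, over all finite extensions of the ground field. By (1), they have only countably many underlying isocrystals. Each of these defines a bundle on the universal curve over $\mathfrak D$, with an integrable connection in all directions. The locus in $\mathfrak D$ where this bundle is not semistable is closed and analytic. Let $Z$ be the union of these loci.

We check that none of them is all of $\mathfrak D$. Complete at a point, and choose an isomorphism $\bar\Q_p\cong\C$. A flat bundle has a unique extension with integrable connection to the formal universal deformation of the curve. So our family has the same completion as the complex isomonodromic family of its fiber. Apply (2) to the irreducible constituents of this fiber. They have degree zero, so the general member of the complex family is semistable. Hence the bundle is semistable over the fraction field of the ring of convergent power series, and so over the fraction field of its completion. This proves the assertion.

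Now let $X$ lie outside $Z$. The bundle $V$ is a successive extension of values of the isocrystals above. It is therefore semistable of degree zero. If $Gr(V)$ were stable with nonzero Higgs field, the last nonzero step of the filtration would be a proper quotient Higgs bundle of $Gr(V)$, and would have positive degree. It is also a subbundle of $V$, which is a contradiction.
\end{proof}

For each $K'$, the set $Z$ has measure zero in $\mathfrak D(K')$. So the conclusion holds for almost every lifting over $K'$. It includes rank two in every genus $g\geq2$.

\end{document}
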